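\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[a4paper,text={6.1in,8.8in},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Robustly dense semigroups of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed connected manifold we find an open set of finite families of $C^\infty$-diffeomorphisms, each of which generates, without inverses, a dense subsemigroup of the identity component of the diffeomorphism group. For a locally dense set of families the semigroup contains any prescribed countable set. On the circle we obtain the latter property in a $C^1$-open set, which proves a conjecture of Berger.
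\end{abstract}

\maketitle

\section{Introduction}

An iterated function system is the semigroup formed by the compositions of finitely many diffeomorphisms. These semigroups describe the central dynamics of skew-products over a horseshoe, where a generator can be applied but cannot be undone. Their robust properties usually come from the blenders of Bonatti and D\'iaz~\cite{BD96}, in the form of a covering condition. For instance, there are open sets of systems which are minimal on the manifold~\cite{HN14} or on its flag bundle~\cite{BBD14}. Berger~\cite{Ber16} carried the covering condition to spaces of jets. Barrientos and Raibekas~\cite{BR21} applied a single covering criterion to the dynamics induced on Grassmannian bundles, on spaces of velocities, and on both at once. In each case the space carrying the induced dynamics has finite dimension and is fixed before the generators are chosen.

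One may ask for the same robustness in the diffeomorphism group itself. In a connected semisimple Lie group, the families that generate a dense subgroup form a non-empty open set~\cite{Kur51,BG03}. The identity component of the diffeomorphism group of a closed manifold also has finitely generated dense subgroups~\cite{Akh15,LRM18}, and explicit generators were recently given on spheres and other homogeneous spaces~\cite{DeT26,JC26}. These results concern specially chosen generators. For homeomorphisms of the interval, every finite family generating a dense subgroup can in fact be perturbed to generate a discrete one~\cite{Akh13}. For semigroups, Asaoka, Shinohara and Turaev~\cite{AST17} found locally generic actions on the interval that realize a dense set of germs, and Berger~\cite{Ber21} found a locally dense set of actions on the circle that contain smooth rotations. Berger conjectured a global version of these results, which we recall in~\S\ref{sec:conj}. It predicts in particular that a locally generic semigroup of circle diffeomorphisms is dense.

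In this paper we prove the conjecture. We also show that the density it predicts holds for \emph{every} family in an open set, and on \emph{every} closed connected manifold. One step of our proof resembles the construction of~\cite{BR21}: we pass to the dynamics induced on velocities, and obtain the desired coincidence there from a covering by products of one-dimensional contractions. Here the velocities are vector fields, and the coincidence is that a composition of generators returns to the identity. Since there are infinitely many directions to cover, the covering has to be rebuilt at every scale from the compositions found at the previous one.

\subsection{Dense semigroups}
Let $M$ be a closed connected smooth manifold of dimension $m\geq1$. We denote by $G=\Diff^\infty_0(M)$ the identity component of its group of $C^\infty$-diffeomorphisms. Unless another topology is named, $G$ carries the $C^\infty$-topology.

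\begin{mainthm}\label{thmA}
There are an integer $R$ and non-empty $C^R$-open sets $\mathscr U_1,\dots,\mathscr U_n\subset G$ such that every subsemigroup of $G$ which meets all of them is dense in $G$.
\end{mainthm}

Thus each family in $\mathscr U_1\times\dots\times\mathscr U_n$ generates a dense semigroup. If an arbitrary finite family generates a dense semigroup, then $n$ of its compositions lie in the sets $\mathscr U_i$, and they remain there after a perturbation. Hence generating a dense semigroup is a $C^R$-open property of finite families. Also, a $C^R$-dense subsemigroup of $G$ is automatically $C^\infty$-dense. For a dense semigroup and any continuous action of $G$, each forward orbit is dense in the corresponding orbit of $G$. So one open set of generators serves at the same time for all the Grassmannian bundles and all the spaces of velocities.

\subsection{Semigroups containing a prescribed countable set}\label{sec:conj}
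A set is \emph{$C^r$-locally dense} if its closure in the $C^r$-topology has non-empty interior. The following conjecture appears in the introduction of~\cite{Ber21}.

\begin{conj}[Berger]
There is a finite set $\mathscr A$ with the following property. For every countable set $\mathcal C\subset\Diff^\infty(\R/\Z)$ there is a subset of $\Diff^\infty(\R/\Z)^{\mathscr A}$ which is $C^r$-locally dense for all $2\le r\le\infty$ and whose elements generate semigroups containing $\mathcal C$.
\end{conj}

Theorem~\ref{thmA} yields a version of this statement in all dimensions, for $R\le r\le\infty$.

\begin{mainthm}\label{thmB}
Let $\mathscr U=\mathscr U_1\times\dots\times\mathscr U_n\times G^3$. For every countable set $\mathcal C\subset G$, the families whose semigroup contains $\mathcal C$ are dense in $\mathscr U$.
\end{mainthm}

The integers $n$ and $R$ given by our proof are large, and we have not tried to optimize them. On the circle a separate argument reaches the low regularities, and it gives the conjecture as stated.

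\begin{mainthm}\label{thmC}
There is a non-empty $C^1$-open set $\mathscr O\subset\Diff^\infty(\R/\Z)^9$ such that, for every countable set $\mathcal C\subset\Diff^\infty(\R/\Z)$, the families whose semigroup contains $\mathcal C$ are $C^\infty$-dense in $\mathscr O$.
\end{mainthm}

Several ideas in the proofs come from other works. Refining a net by means of commutators is the principle of the Solovay--Kitaev algorithm~\cite{DN06}, and iterated commutators of diffeomorphisms near the identity were studied by Ghys~\cite{Ghy93}. In finite dimension, Bouland and Giurgic\u a-Tiron~\cite{BGT21} dispensed with inverses by making conjugates of the first-order errors cancel. Proposition~\ref{prop:sum} is our substitute for their cancellation. The loss of derivatives is handled by interpolation, as in Nash--Moser schemes. The use of Diophantine rotations in Theorem~\ref{thmC} follows~\cite{Ber21}, and the encoding of many commutators in one diffeomorphism is a classical device, used in~\cite{Avi08,LRM18}.

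\subsection{Notation}
We embed $M$ in a Euclidean space and give it the induced metric. The $C^\sigma$-norm of a map or of a vector field is $\|\cdot\|_\sigma$, and $|f|_\sigma=1+\|f-\id\|_\sigma$ for $f\in G$. Products are compositions. We write $f_*V$ for the push-forward of a vector field $V$, and $e^V$ for its time-one map.

\subsection{Structure of the paper}
In \S\ref{sec:nets} we introduce nets and state the refinement theorem on which Theorem~\ref{thmA} rests. The action of $G$ on velocities is studied in \S\ref{sec:smoothing}. In \S\ref{sec:inverses} we use a covering criterion to approximate inverses by compositions of generators. Theorem~\ref{thmA} is proved in \S\ref{sec:density}, and Theorems~\ref{thmB} and~\ref{thmC} in \S\ref{sec:countable}.

\section{Nets}\label{sec:nets}

\subsection{Velocities}
For a vector field $V$ set $\Exp V(x)=\exp_xV(x)$. If $f$ is $C^0$-close to the identity, its \emph{velocity} $v(f)$ is the small vector field such that $f=\Exp v(f)$. Fix $\varrho>0$ so small that, whenever $\|f-\id\|_1\le\varrho$, the maps $\Exp(\tau v(f))$, $0\le \tau\le1$, are diffeomorphisms uniformly $C^1$-close to the identity. For such $f$ the norms $\|v(f)\|_\sigma$ and $\|f-\id\|_\sigma$ are comparable.

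We use the standard interpolation and composition inequalities (see~\cite[Appendix~A]{Hor76}). For $1\le\sigma\le r$,
\begin{gather}
\|V\|_\sigma\le C\|V\|_0^{1-\sigma/r}\|V\|_r^{\sigma/r},\label{eq:interp}\\
|fg|_\sigma\le C\big(|f|_\sigma|g|_1^\sigma+|f|_1|g|_\sigma\big),\label{eq:comp}
\end{gather}
and $|f^{-1}|_\sigma\le C|f|_\sigma$ as long as $|f^{\pm1}|_1$ stay bounded. If $|g|_1$ is bounded, the composition inequality for $(f-\id)\circ g$ gives
\[
\|fg-\id\|_\sigma\le(1+C\|f-\id\|_1)\|g-\id\|_\sigma+C\|f-\id\|_\sigma .
\]
By induction we obtain, with a constant independent of $p$,
\begin{equation}\label{eq:long}
\|f_1\cdots f_p-\id\|_\sigma\le C\sum\|f_i-\id\|_\sigma\qquad\text{if $\sum\|f_i-\id\|_1$ is bounded.}
\end{equation}
If $f$ is $\Lambda$-Lipschitz and $k$ is a power of two, applying~\eqref{eq:comp} to the successive squares gives
\begin{equation}\label{eq:power}
|f^k|_\sigma\le k^{C}\Lambda^{k\sigma}|f|_\sigma .
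\end{equation}
Finally, Taylor's formula describes the dynamics induced on velocities. Near the identity,
\begin{gather}
\Big\|v(f_1\cdots f_p)-\sum v(f_i)\Big\|_0\le C\Big(\sum\|f_i-\id\|_1\Big)^2,\label{eq:sum}\\
\|v(ufu^{-1})-u_*v(f)\|_0\le C|u|_2^2\,\|f-\id\|_0^2,\label{eq:conj}\\
\big\|v(fgf^{-1}g^{-1})-[v(g),v(f)]\big\|_0\le C\,ab(a+b).\label{eq:comm}
\end{gather}
Here $a=\|f-\id\|_2$ and $b=\|g-\id\|_2$, and $u\in G$ is any element such that $|u|_1\|f-\id\|_0$ is small.

\subsection{The refinement theorem}\label{sec:conventions}
Two integers $K$ and $L$, depending only on $M$, will be chosen later. Set $\kappa=4K+6$. To an integer $\nu\geq1$ and a number $\omega>1$ we associate
\[
\eps=\omega^{-\nu},\qquad s=(\kappa+2)\nu,\qquad R=L\nu .
\]
For a finite set $\mathcal N\subset G$ let $H_\sigma(\mathcal N)=\max_{g\in\mathcal N}|g|_\sigma$.

\begin{defi}
A finite set $\mathcal N\subset G$ is a \emph{$(\nu,\omega)$-net} if
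\begin{enumerate}[label=\textup{(N\arabic*)}]
\item\label{N1} for every $f\in G$ with $\|f-\id\|_s\le\varrho$ there is $g\in\mathcal N$ with $\|f-g\|_0\le\eps$;
\item\label{N2} $H_R(\mathcal N)\le\omega^{R/2}$.
\end{enumerate}
\end{defi}

One can think of $\eps$ as the size of the errors and of $\omega$ as a bound for their frequency.

\begin{thm}\label{thm:refine}
For a suitable choice of $K$ and $L$ there is $\nu_0$ with the following property. Let $\nu\geq\nu_0$ and let $\omega$ be large enough, depending only on $M$ and $\nu$. Then the semigroup generated by any $(\nu,\omega)$-net $\mathcal N$ contains a $(\nu,\omega^\kappa)$-net $\mathcal N'$ such that
\begin{equation}\label{eq:growth}
H_\sigma(\mathcal N')\le C_{\nu,\sigma}\,\omega^{R+K\sigma}H_\sigma(\mathcal N)\qquad\text{for all $\sigma\geq1$.}
\end{equation}
\end{thm}

The proof ends in~\S\ref{sec:proof-refine}. Until then $\mathcal N$ is a $(\nu,\omega)$-net, $S$ is the semigroup it generates, and $H_\sigma=H_\sigma(\mathcal N)$. We adopt the following conventions.

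Constants $C$ may depend on $M$, on $\nu$ and on the order of the norm, but never on $\omega$ or $\mathcal N$. The symbol $O(1)$ denotes a quantity bounded in terms of $M$ alone. For vector fields, $V=W+O(\eta)$ means $\|V-W\|_0\le C\eta$. The integer $K$ and a further integer $B$ are fixed in~\eqref{eq:constants} in terms of $M$. Then we take $L$ and $\nu_0$ large, and $\omega$ is taken large last. In particular, a factor $C\omega^{O(1)}$ is smaller than any negative power of $\eps$ whose exponent depends only on $M$.

We call $f\in G$ \emph{tame} if $|f|_\sigma\le C\eps^{-O(1)}H_\sigma$ for all $\sigma\geq1$. A tame map has $C^R$-norm at most $C\eps^{-O(1)}\omega^{R/2}$. Since $L$ is large, \eqref{eq:interp} gives the following rule, which we use constantly.
\begin{enumerate}[label=(I)]
\item\label{I} Let $f,f'$ be maps or vector fields with $C^R$-norms at most $C\eps^{-O(1)}\omega^{R/2}$. If $\|f-f'\|_0\le C\eta$ with $\eta\geq\eps^{O(1)}$, then $\|f-f'\|_\sigma\le C\eta\,\omega^\sigma$ for all $\sigma\le R$.
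\end{enumerate}
So it suffices to follow errors in the $C^0$-norm, each derivative costing a factor $\omega$.

\subsection{Letters and words}
Set $\omega_0=\eps^{-1/(6s)}\le\omega^{1/2}$. A vector field $Z$ is \emph{slow} if $\|Z\|_\sigma\le C\omega_0^\sigma$ for all $\sigma\geq0$. Fix a compact set $\mathcal K\subset G$ containing the maps $g_j$ of Lemma~\ref{lem:average} and the set $\mathcal K_0$ of Proposition~\ref{prop:sum} below; these depend only on $M$. A \emph{model} is either an element of $\mathcal K$ or a map $\Exp(\delta Z)$, where $Z$ is slow and $0<\delta\le\eps^{1/4}$.

If $u$ is a model, then $u$ and $u^{-1}$ are products of at most $C$ factors $f$ with $\|f-\id\|_s\le\varrho$ and $|f|_R\le C\omega^{R/2}$. For $u\in\mathcal K$ this holds because $\mathcal K$ is compact and $G$ is connected. In the other case one factor suffices, since $\|\delta Z\|_s\le C\eps^{1/12}$. Replace each factor by an element of $\mathcal N$ given by~\ref{N1}. By~\ref{I} and~\eqref{eq:comp} we obtain tame elements of $S$ at $C^0$-distance at most $C\eps$ from $u$ and from $u^{-1}$. The first one is denoted by $\tilde u$ and called a \emph{letter}. Letters and their inverses are tame and bounded in $C^3$.

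A \emph{word} is a formal product of letters and inverses of letters. We do not simplify words, and we use the same symbol for the element of $G$ that a word represents. This element need not belong to $S$. A word is \emph{balanced} if each letter occurs in it as many times as its inverse.

\begin{lem}\label{lem:small}
Let $Z$ be slow and $\eps^{B+1}\le\alpha\le\eps^{1/2}$. There is a balanced word $w$ of length $O(1)$, whose letters are at $C^0$-distance at most $C\eps^{1/4}$ from the identity, such that
\[
\|v(w)-\alpha Z\|_0\le\alpha\,\eps^{1/5}.
\]
\end{lem}

\begin{proof}
If $W$ is a vector field supported in a chart and $W^1$ is its first component, then
\[
[\partial_1,x_1W]-[x_1\partial_1,W]=W+W^1\partial_1 ,
\]
and the map $W\mapsto W+W^1\partial_1$ is invertible. By a partition of unity, there are finitely many vector fields $U_i$ and endomorphisms $\Theta_i$ of $TM$ such that $Z=\sum_i[U_i,\Theta_iZ]$ for all $Z$. Choose an integer $2\le p\le4B+4$ such that $\delta=\alpha^{1/p}$ lies in $[\eps^{1/2},\eps^{1/4}]$. Iterating the last identity, we write $Z$ as a sum of $O(1)$ brackets
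\[
[Z_p,[Z_{p-1},\dots,[Z_2,Z_1]\dots]]
\]
of slow fields. For each of them let $a_k$ be the letter with model $\Exp(\delta Z_k)$, so that $v(a_k)=\delta(Z_k+O(\eps^{1/2}))$. Put $w_1=a_1$ and $w_k=w_{k-1}a_kw_{k-1}^{-1}a_k^{-1}$. These words are tame, and by induction~\eqref{eq:comm} and~\ref{I} give
\[
v(w_k)=\delta^k\big([Z_k,\dots,[Z_2,Z_1]\dots]+O(\eps^{1/4}\omega^{O(1)})\big).
\]
Let $w$ be the product of the words $w_p$ associated with all the brackets, and apply~\eqref{eq:sum}.
\end{proof}

\section{Smoothing by conjugation}\label{sec:smoothing}

By~\eqref{eq:sum} and~\eqref{eq:conj}, a product of conjugates of $f$ has velocity close to $\sum u_{i*}v(f)$. In this section we show that such sums can be used to smooth a vector field. We first allow real weights, and afterwards only positive integers. Nets play no role here, and the constants depend only on $M$ and on the order of the norms.

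\subsection{Real weights}
Fix vector fields $F_1,\dots,F_D$ spanning every tangent space. For a family $X=(X_1,\dots,X_D)$ of vector fields and $t\in\R^D$ set $T^X_t=e^{t_1X_1}\cdots e^{t_DX_D}$. Choose an open cube $I\subset\R^D$ centered at $0$ such that, for $X$ in a $C^1$-neighborhood of $F$ and all $x\in M$, the maps $t\mapsto(T_t^X)^{\pm1}(x)$ are uniformly submersive on $\overline I$. For $\rho\in C_c^\infty(I)$ define
\[
\mathcal A^X_\rho W=\int\rho(t)\,(T^X_t)_*W\,dt .
\]
We omit the superscript when $X=F$.

\begin{lem}\label{lem:average}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=0.8cm]
\item\label{av1} Let $\omega\geq1$, and let $X$ be $C^1$-close to $F$ with $\|X_l\|_{i+1}\le C\omega^i$ for $0\le i\le\sigma$. Then
\[
\|\mathcal A^X_\rho W\|_\sigma\le C\big(\|\rho\|_\sigma+\omega^\sigma\|\rho\|_0\big)\|W\|_0 .
\]
\item\label{av2} There are finitely many $g_j\in G$, vector fields $Y_j$, and linear maps $V\mapsto\rho_j[V]\in C^\infty_c(I)$ with $\|\rho_j[V]\|_\sigma\le C\|V\|_\sigma$ for all $\sigma$, which have the following property. For $k\geq1$ and $\lambda=2^{-k}$, the fields $\Delta_j=\lambda^{-m-1}(g_j^k)_*Y_j$ satisfy $\|\Delta_j\|_\sigma\le C\lambda^{-m-\sigma}$ and
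\[
\Big\|V-\sum_j\mathcal A_{\rho_j[V]}\Delta_j\Big\|_0\le C\lambda\|V\|_1 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\Phi(t,x)=(T_t^X)^{-1}(x)$. By the variational equations and Gronwall's inequality, the derivatives of order $i+1\le\sigma+1$ of $T^X$ and $\Phi$ in $(t,x)$ are bounded by $C\omega^i$. The integrand is $\rho(t)\,a(t,x)\,W(\Phi(t,x))$, where $a=DT^X_t\circ\Phi$. Since $\partial_t\Phi$ is onto, each $x$-derivative of $W\circ\Phi$ is a combination of its $t$-derivatives, with coefficients that are smooth functions of the $1$-jet of $\Phi$. The derivatives of order $i$ of these coefficients and of $a$ are bounded by $C\omega^i$. The estimate follows by differentiating $\sigma$ times and integrating by parts in $t$ each time.

(ii) By a partition of unity we may assume that $V$ is supported in a fixed compact subset $Q$ of the open set $\{T_t(x_0):t\in I\}$. Take a chart centered at $x_0=0$ and containing the unit ball. Let $\beta\geq0$ be a bump function supported in this ball with $\int\beta=1$, and let $g\in G$ equal $x\mapsto x/2$ on the ball. For $1\le j\le m$ put $g_j=g$ and $Y_j=\beta\,\partial_j$. Then $\Delta_j=\lambda^{-m}\beta(x/\lambda)\,\partial_j$.

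For $W$ supported in the chart we have $\mathcal A_\rho W=\int K_\rho(\cdot,z)W(z)\,dz$. Here $K_\rho(\cdot,z)$ is the density of the image of $\rho(t)J_t(z)DT_t(z)\,dt$ under the submersion $t\mapsto T_t(z)$, and $J_t$ is the Jacobian of $T_t$. Hence $\|K_\rho\|_1\le C\|\rho\|_1$, and
\[
\mathcal A_\rho\Delta_j=K_\rho(\cdot,0)\partial_j+O(\lambda\|\rho\|_1).
\]
Choose $\zeta\in C_c^\infty(I)$ such that the image of $\zeta(t)J_t(0)\,dt$ has density $1$ on $Q$. Let $\rho_j[V](t)$ be the $j$-th coordinate of $\zeta(t)DT_t(0)^{-1}V(T_t(0))$. Then $\sum_jK_{\rho_j[V]}(\cdot,0)\partial_j=V$.
\end{proof}

\subsection{Positive integer weights}
The sum in the next proposition is not divided by its number of terms. For this reason it cannot be obtained by just rounding a Riemann sum for $\mathcal A_\rho$: a single rounding error is already too large.

\begin{prop}\label{prop:sum}
There are integers $A,s_0\geq1$ and a compact set $\mathcal K_0\subset G$ with the following property. For every small $h>0$ there are $u_1=\id,u_2,\dots,u_N\in\mathcal K_0$, not necessarily distinct, such that $N\le Ch^{-A}$ and $\sum_iu_{i*}=\mathcal P+\mathcal R$, where the linear operators $\mathcal P$ and $\mathcal R$ satisfy
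\begin{equation}\label{eq:PR}
\|\mathcal PV\|_\sigma\le Ch^{-A}\|V\|_0,\qquad\|\mathcal RV\|_\sigma\le Ch\|V\|_{\sigma+s_0}\qquad\text{for all $\sigma\geq0$.}
\end{equation}
\end{prop}

We will need a theorem of Gariboldi and Gigante~\cite{GG21}. \emph{On a closed connected oriented Riemannian manifold of dimension $d$, for every $0<h<1$ there are $n_h\le Ch^{-d}$ points whose equal-weight average agrees with the normalized integral on all eigenfunctions of the Laplacian with eigenvalue at most $h^{-2}$.} Truncating the eigenfunction expansion, we see that these points $p_l$ satisfy
\begin{equation}\label{eq:design}
\Big|\sum_l\Psi(p_l)-n_h\int\Psi\Big|\le C_b\,h^b\|\Psi\|_{b+2d}\qquad\text{for every integer $b\geq1$.}
\end{equation}
In particular, they become dense as $h\to0$.

\begin{proof}[Proof of Proposition~\ref{prop:sum}]
Let $\mathcal F$ be a connected component of the orthonormal frame bundle of $M$. It is parallelizable, and hence orientable. Let $d=\dim\mathcal F$ and let $p_l\in\mathcal F$ be as in~\eqref{eq:design}. Set
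\[
c=d+D,\qquad A=3c+2,\qquad b=3c+3,\qquad s_0=b+2c+1 .
\]
We write $[u]=u_*$. In this proof $O(h^a)$ denotes an operator that satisfies the second estimate of~\eqref{eq:PR} with $h^a$ in place of $h$, and $\mathrm{Sm}(h^{-a})$ denotes one that satisfies the first with $h^{-a}$ in place of $h^{-A}$. A family of diffeomorphisms is \emph{bounded} if it lies in a compact subset of $G$ independent of $h$.

\smallskip\noindent\emph{Step 1: moves.}
Let $\mathbb B\subset\R^m$ be a closed ball about $0$ whose radius is less than the injectivity radius. For a frame $p$ at $x$ let $\iota_p(z)=\exp_x(pz)$, $z\in\mathbb B$. Choose finitely many $q_j\in\mathcal F$ such that the interiors $U_j$ of the sets $\iota_{q_j}(\mathbb B)$ cover $M$. Isotopy extension along a shortest path from $q_j$ to $p$ gives a bounded family $u_{j,p}\in G$ with $u_{j,p}=\iota_p\iota_{q_j}^{-1}$ on $\overline{U_j}$. It need not be continuous in $p$.

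For fixed $z$ the map $p\mapsto\iota_p(z)$ is a submersion, since it is the projection of the time-one map of a horizontal vector field on $\mathcal F$. Therefore the operator $W\mapsto\int\iota_{p*}W\,dp$, acting on fields supported in $\mathbb B$, has a smooth kernel. If $\psi$ is supported in $U_j$, so is $([\psi]-1)V$ for every $V$. Applying~\eqref{eq:design} to the derivatives of $\iota_{p*}W$ at each point of $M$, we get
\begin{equation}\label{eq:sea}
\sum_l\big([u_{j,p_l}\psi]-[u_{j,p_l}]\big)=\mathrm{Sm}(h^{-d})+O(h^b),
\end{equation}
uniformly for $\psi$ in a bounded family. We call a term of this sum a \emph{move with base $(j,l)$}. By~\eqref{eq:sea}, the opposite of a move is a sum of moves with distinct bases, up to $\mathrm{Sm}(h^{-d})+O(h^b)$.

\smallskip\noindent\emph{Step 2: fractional weights.}
Join each map $w=u_{j,p}T_t$, $t\in I$, to the identity by a smooth path $(w_\tau)_{0\le\tau\le1}$. By compactness we can do this with uniform bounds on all derivatives in $(\tau,x)$. Let $\mathcal K_1\subset G$ be a compact set containing all the paths.

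We claim that, if $h$ is small, $w'\in\mathcal K_1$, and $\Omega\subset M$ is a ball of sufficiently small fixed radius, then
\begin{equation}\label{eq:reembed}
\Omega\subset U_j\quad\text{and}\quad w'=u_{j,p_l}\psi\ \text{ on $\Omega$}
\end{equation}
for some $j$, $l$ and some $\psi$ supported in $U_j$ and lying in a bounded family. Indeed, given $(w'_0,x_0)\in\mathcal K_1\times M$, choose $j$ with $x_0\in U_j$. Choose $p_*\in\mathcal F$ over $w'_0(x_0)$ such that the germ of $\iota_{q_j}\iota_{p_*}^{-1}w'_0$ at $x_0$ preserves the orientation of $U_j$. This is automatic if $M$ is orientable, and otherwise $\mathcal F$ contains all the frames. That germ is the germ of some $\psi_0\in G$ supported in $U_j$. For $(w',p)$ near $(w'_0,p_*)$ the map $\psi_0^{-1}\iota_{q_j}\iota_p^{-1}w'$ is close to the identity near $x_0$. Cutting it off in the chart gives $\psi$, depending continuously on $(w',p)$, such that $w'=u_{j,p}\psi$ on a fixed neighborhood of $x_0$. The claim follows from the compactness of $\mathcal K_1\times M$ and the fact that the points $p_l$ become dense.

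Let $(\chi_i)$ be a finite partition of unity subordinate to such balls. Define $Z_\tau$ by $\partial_\tau w_\tau=Dw_\tau\,Z_\tau$, so that $\partial_\tau[w_\tau]V=-(w_\tau)_*[Z_\tau,V]$. Let $0\le\vartheta\le1$ and $k_0=\lceil h^{-c-1}\rceil$. A Riemann sum over $\tau\in\{0,1/k_0,\dots,1-1/k_0\}$ gives
\[
\vartheta([w]-1)=\sum_{\tau,i}\big([w_\tau\phi_{\tau,i}]-[w_\tau]\big)+O(h^{c+1}),\qquad\phi_{\tau,i}=e^{\vartheta\chi_iZ_\tau/k_0}.
\]
The term with indices $\tau,i$ depends only on the restriction of $w_\tau$ to the support of $\chi_i$. By~\eqref{eq:reembed} it equals $[u_{j,p_l}\psi\phi_{\tau,i}]-[u_{j,p_l}\psi]$, which is the difference of two moves. Using Step~1 we conclude that
\begin{equation}\label{eq:fraction}
\vartheta([w]-1)=(\text{a sum of moves})+\mathrm{Sm}(h^{-2c-1})+O(h^{c+1}),
\end{equation}
where each base is used at most $Ch^{-c-1}$ times.

\smallskip\noindent\emph{Step 3: rounding.}
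Fix $\rho\in C_c^\infty(I)$ with $\rho\geq0$ and $\rho(0)=1$. Choose $Q\in[h^{-2c-2},h^{-2c-2}+1]$ such that $Q\sum_{t\in h\Z^D}\rho(t)$ is an integer. By Poisson summation, $\sum_t\rho(t)[T_t]=h^{-D}\mathcal A_\rho+O(h^b)$. Together with Lemma~\ref{lem:average}\ref{av1} for $X=F$, this gives
\[
\sum_{j,l,t}Q\rho(t)\,[u_{j,p_l}T_t]=\mathrm{Sm}(h^{-A})+O(h).
\]
The sum has at most $Ch^{-c}$ terms, and its total weight is an integer $N\le Ch^{-A}$. Split each weight into its integer part and its fractional part $\vartheta$, and write $\vartheta[w]=\vartheta[\id]+\vartheta([w]-1)$. The fractional parts add up to an integer, which we assign to $[\id]$. Replace each $\vartheta([w]-1)$ by the sum of moves in~\eqref{eq:fraction}. This changes the operator by $\mathrm{Sm}(h^{-A})+O(h)$ and preserves the total weight.

All weights are now integers. The moves subtract at most $Ch^{-2c-1}$ from the weight of each $[u_{j,p_l}]$, which was $\lfloor Q\rfloor$. So for small $h$ no weight is negative, and we have a sum of $N$ operators $[u_i]$ with $u_i$ in a bounded family. Multiplying on the left by $[u_1^{-1}]$, we may assume that $u_1=\id$.
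\end{proof}

\section{Approximation of inverses}\label{sec:inverses}

The words of Lemma~\ref{lem:small} contain inverses, and so far these are only approximated in $S$ with error $C\eps$. The purpose of this section is to make that error negligible.

\begin{prop}\label{prop:inverses}
For every letter $a$ there is a tame $a^*\in S$ such that $\|aa^*-\id\|_0\le\eps^B$.
\end{prop}

The idea is the following. Replacing inverses by approximate inverses in a word of small letters produces an error which, to first order, does not depend on the order of the letters. We may therefore fix the letters first, and with them the error. Proposition~\ref{prop:sum} makes this error smooth, so that it essentially lies in a cube of finite dimension. We are still free to choose the order of the letters, and the resulting commutators cover the cube.

\subsection{The covering criterion}
The maps $\phi_\pm(x)=(x\pm1)/2$ satisfy
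\[
[-1,1]=\phi_-([-1,1])\cup\phi_+([-1,1]).
\]
This is the limit case of the covering used, coordinate by coordinate, in~\cite[\S2.2 and \S5.2]{BR21}. Iterating it, we see that each point of $[-1,1]$ is within $2^{-k_1}$ of a sum $\sum_{k=1}^{k_1}\pm2^{-k}$.

We apply this in the following coordinates. Take an $L^2$-orthonormal basis of eigenfields of the connection Laplacian, keep those with eigenvalue at most $\omega_0^2$, and multiply them by $\omega_0^{-m}$. By Weyl's law and the Sobolev inequalities we obtain at most $C\omega_0^m$ slow fields $Z_\beta$. Moreover, every vector field $V$ satisfies, for all $\sigma$,
\begin{equation}\label{eq:expansion}
V=\sum_\beta c_\beta Z_\beta+O\big(\omega_0^{-\sigma}\|V\|_{\sigma+2m}\big),\qquad|c_\beta|\le C\omega_0^m\|V\|_0 .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:inverses}}
With $A$ as in Proposition~\ref{prop:sum}, set
\[
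\ell=A+3,\qquad A_1=A(\ell+1)+1,\qquad h=\eps^{1/(10A_1+40)} .
\]
Let $u_1,\dots,u_N$ and $\Sigma=\sum u_{i*}=\mathcal P+\mathcal R$ be given by that proposition. Consider the numbers $\eta=\eps^{9/10}h^i$, $i\geq0$, which are at least $\eps^B$. There are $O(1)$ of them. For each one put $\alpha=\eta h^{-A_1}$, so that
\begin{equation}\label{eq:sizes}
\alpha\le\eps^{4/5},\qquad\alpha\,\eps^{1/5}\le\eta h^4,\qquad\alpha^2\omega^{O(1)}\le\eta\,\eps^{1/5}.
\end{equation}
Let $k_1$ be the least integer with $2^{-k_1}\alpha\le\eta h^3$. For each $\beta$ and $1\le k\le k_1$, Lemma~\ref{lem:small} gives a balanced word $w_{\beta,k}$ with
\begin{equation}\label{eq:switch}
v(w_{\beta,k})=2^{-k}\alpha Z_\beta+O(2^{-k}\alpha\,\eps^{1/5}).
\end{equation}
The number of pairs $(\beta,k)$ is at most $C\omega_0^m\log(1/\eps)\le h^{-1}$.

Let $\mathcal L$ be the list formed by the given letter, by $\tilde u_2,\dots,\tilde u_N$, and by the letters of the words $w_{\beta,k}$ for all the values of $\eta$. It has at most $Ch^{-A}$ entries. Consider the statement
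\begin{enumerate}
\item[$(P_\eta)$] for each $a\in\mathcal L$ there is a tame $a^*\in S$ with $\|aa^*-\id\|_0\le\eta$.
\end{enumerate}
It holds for $\eta=\eps^{9/10}$ by the construction of the letters. It suffices to prove that $(P_\eta)$ implies $(P_{\eta h})$. So assume $(P_\eta)$, and put $E_a=v(aa^*)$. By~\ref{I} the maps $a^*=a^{-1}(aa^*)$ are bounded in $C^1$.

\subsubsection*{The error of a word}
For a word $w$ let $w^+\in S$ be obtained by replacing each $a^{-1}$ with $a^*$. Let $E(w)$ be the sum of the fields $E_a$ over the occurrences of inverses in $w$. Suppose that $w$ is one of
\[
w_{\beta,k}^2,\qquad w_{\beta,k}^{-2},\qquad w_{\beta,k}^{}w_{\beta,k}^{-1}.
\]
Then $w^+w^{-1}$ is a product of conjugates of the maps $aa^*$ by initial segments of $w$. These segments are $C\eps^{1/4}\omega$-close to the identity in $C^1$. By \eqref{eq:sum}, \eqref{eq:conj} and~\eqref{eq:sizes},
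\begin{equation}\label{eq:plus}
v(w^+)=v(w)+E(w)+O(\eta\,\eps^{1/5}).
\end{equation}
Since $w_{\beta,k}$ is balanced, $E(w)=2E(w_{\beta,k})$ in all three cases. Put
\[
E=\sum_{a\in\mathcal L}E_a+2\sum_{\beta,k}E(w_{\beta,k}).
\]
By~\ref{I} we have $\|E\|_\sigma\le Ch^{-A}\eta\,\omega^\sigma$ for $\sigma\le R$.

\subsubsection*{Smoothing the error}
For $0\le p\le\ell$ define inductively
\begin{equation}\label{eq:W}
W_p=\prod_{a\in\mathcal L}\big(a\,\Gamma_{a,p}\,a^*\big)\ \prod_{\beta,k}\big(w_{\beta,k}^{}w_{\beta,k}^{-1}\big)^+\in S .
\end{equation}
Here $\Gamma_{a,p}=W_0\cdots W_{p-1}$ if $a$ is one of the entries $\tilde u_2,\dots,\tilde u_N$. For the other entries, and for $p=0$, it is the empty product. We call the factors in parentheses \emph{blocks}. We claim that the blocks and the maps $W_p$ are tame, and that
\begin{equation}\label{eq:vW}
v(W_p)=\Sigma^pE+O\big(h^{-A(p+1)}\eta\,\eps^{1/5}\big).
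\end{equation}
Assume this for the smaller indices. Then $\Gamma_{a,p}$ is tame and $Ch^{-Ap}\eta$-close to the identity. The blocks are tame by~\eqref{eq:comp}. Since $\|\tilde u_i-u_i\|_1\le C\eps\omega$, formulas \eqref{eq:sum} and~\eqref{eq:conj} give
\[
v(\tilde u_i\,\Gamma_{\tilde u_i,p}\,\tilde u_i^*)=E_{\tilde u_i}+u_{i*}\big(E+\Sigma E+\dots+\Sigma^{p-1}E\big)+O\big(h^{-Ap}\eta\,\eps^{1/5}\big).
\]
By~\ref{I}, the $C^1$-distances from the blocks to the identity add up to at most $\alpha\omega$. So $W_p$ is tame by~\eqref{eq:long}. By \eqref{eq:sum}, \eqref{eq:sizes} and~\eqref{eq:plus}, its velocity equals
\[
E+(\Sigma-1)(E+\dots+\Sigma^{p-1}E)=\Sigma^pE
\]
up to the error in~\eqref{eq:vW}. This proves the claim.

Now $\Sigma^\ell E=V+\mathcal R^\ell E$, where $V=\sum_{i<\ell}\Sigma^i\,\mathcal P\,\mathcal R^{\ell-1-i}E$. The operator $\Sigma$ has norm at most $Ch^{-A}$ on each space $C^\sigma$, and $\mathcal R=\Sigma-\mathcal P$ has norm at most $Ch^{-A}$ on $C^0$. With~\eqref{eq:PR} we obtain
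\[
\|V\|_\sigma\le Ch^{-A(\ell+1)}\eta=C\alpha h\quad\text{for all $\sigma$},\qquad
\|\mathcal R^\ell E\|_0\le Ch^{\ell-A}\eta\,\omega^{\ell s_0}\le\eta h^2 .
\]
Taking $\sigma$ large in~\eqref{eq:expansion} we conclude that
\begin{equation}\label{eq:cube}
\Sigma^\ell E=\sum_\beta c_\beta Z_\beta+O(\eta h^2)\qquad\text{with $|c_\beta|\le\alpha$.}
\end{equation}

\subsubsection*{Covering the error}
By the covering criterion there are signs $\varsigma_{\beta,k}=\pm1$ such that
\begin{equation}\label{eq:signs}
\Big|c_\beta+2\alpha\sum_{k=1}^{k_1}\varsigma_{\beta,k}2^{-k}\Big|\le2\eta h^3\qquad\text{for all $\beta$.}
\end{equation}
In formula~\eqref{eq:W} for $p=\ell$, replace each block $(w_{\beta,k}^{}w_{\beta,k}^{-1})^+$ by $(w_{\beta,k}^{2\varsigma_{\beta,k}})^+$. The maps $\Gamma_{a,\ell}$ are left unchanged. Let $W$ be the product of the resulting blocks, taken in any order. Their $C^1$-distances to the identity add up to at most $\alpha\omega^{O(1)}$. By~\eqref{eq:plus} the replacement does not affect the terms that make up $E$. So the computation that gave~\eqref{eq:vW}, together with \eqref{eq:sizes} and~\eqref{eq:switch}, yields
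\[
v(W)=\Sigma^\ell E+2\alpha\sum_{\beta,k}\varsigma_{\beta,k}2^{-k}Z_\beta+O(\eta h^2).
\]
By \eqref{eq:cube} and~\eqref{eq:signs} we get $\|W-\id\|_0\le C\eta h^2\le\eta h$.

Given $a\in\mathcal L$, put the block of $a$ first. Then $a^{-1}W$ belongs to $S$, and it is tame by \eqref{eq:comp} and~\eqref{eq:long}. Taking it as the new $a^*$ proves $(P_{\eta h})$. \qed

\section{Robust density}\label{sec:density}

We now prove Theorem~\ref{thm:refine} and deduce Theorem~\ref{thmA}. The errors of the net have frequency at most $\omega$. Conjugating by a contraction, we produce a velocity concentrated at a scale much smaller than $1/\omega$. We average it along the flows that the net actually realizes, errors included. Such averages again have frequency at most $\omega$, so they can be used repeatedly to correct their own errors. In this way every regular vector field is represented with precision far better than $\eps$. Proposition~\ref{prop:inverses} then turns these representations into elements of $S$.

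\subsection{Representation of vector fields}
Let $F_l$, $g_j$ and $Y_j$ be as in Lemma~\ref{lem:average}. Choose $\Lambda\geq2$ larger than the Lipschitz constants of all the maps $g_j^{\pm1}$, and set
\begin{equation}\label{eq:constants}
K=\lceil18\log_2\Lambda\rceil,\qquad B=4(D+2)(\kappa+2).
\end{equation}
Let $k$ be a power of two such that $\lambda=2^{-k}$ lies in $[\omega^{-6},\omega^{-3}]$. Then $\Lambda^{3k}\le\omega^K$. Choose $\theta\in[\eps^{\kappa+2},2\eps^{\kappa+2}]$ with $1/\theta\in\Z$, and put $\delta=\theta^{D+2}$. Thus $\omega^{-s}\le\theta$ and $\eps^B\le\delta^4$.

Lemma~\ref{lem:small}, with $\alpha=\delta$, provides words $\gamma_l$ for the fields $F_l$ and words $y_j$ for the fields $Y_j$. Define
\[
X_l=\delta^{-1}v(\gamma_l),\qquad\widehat\Delta_j=\delta^{-1}\lambda^{-m-1}(\tilde g_j^k)_*v(y_j).
\]
By~\ref{I} we have $\|\tilde g_j^{\pm1}-g_j^{\pm1}\|_3\le C\eps\omega^3$, and passing to the $k$-th iterate costs a factor $\omega^{O(1)}$. Therefore
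\begin{equation}\label{eq:close}
\|X_l-F_l\|_i\le C\eps^{1/5}\omega^i\quad(i\le R),\qquad\|\widehat\Delta_j-\Delta_j\|_1\le\eps^{1/5}\omega^{O(1)} .
\end{equation}

\begin{lem}\label{lem:represent}
If $\|V\|_s\le C$, there are $\rho_j\in C^\infty_c(I)$ with $\|\rho_j\|_1\le C\omega^2$ such that
\[
V=\sum_j\mathcal A^X_{\rho_j}\widehat\Delta_j+O(\theta).
\]
\end{lem}

\begin{proof}
Consider the linear operator $\mathcal EW=W-\sum_j\mathcal A^X_{\rho_j[W]}\widehat\Delta_j$. By~\eqref{eq:close}, the fields $(T_t^X)_*\widehat\Delta_j$ and $(T_t)_*\Delta_j$ differ by at most $\eps^{1/5}\omega^{O(1)}\le\lambda$. Also $\|\widehat\Delta_j\|_0\le C\omega^{6m}$. Put $\sigma=(6m+1)s$, which is less than $R$. The two parts of Lemma~\ref{lem:average} give
\[
\|\mathcal EW\|_0\le C\omega^{-3}\|W\|_1,\qquad
\|\mathcal EW\|_\sigma\le C\omega^{6m}\big(\|W\|_\sigma+\omega^\sigma\|W\|_0\big).
\]
Mollifying $V$ at scale $1/\omega$, we obtain $V_0$ such that
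\begin{equation}\label{eq:mollify}
\|V-V_0\|_0\le C\omega^{-s},\qquad\|V_0\|_1\le C,\qquad\|V_0\|_i\le C\omega^i\quad\text{for all $i$.}
\end{equation}
Let $V_p=\mathcal E^pV_0$. We claim that, for $0\le p\le s$,
\[
\|V_p\|_0\le C\omega^{-p},\qquad\|V_p\|_\sigma\le C\omega^{6mp+\sigma},\qquad\|V_p\|_1\le C\omega^{2-p}.
\]
The first two bounds imply the third by~\eqref{eq:interp}, because $(6m+1)p\le\sigma$. The three bounds for $p$ imply the first two for $p+1$. This proves the claim. Take $\rho_j=\rho_j[V_0+\dots+V_{s-1}]$. Then $\sum_j\mathcal A^X_{\rho_j}\widehat\Delta_j=V_0-V_s$, and the lemma follows.
\end{proof}

\subsection{Realization in the semigroup}

\begin{lem}\label{lem:realize}
If $\|V\|_s\le C$, there is $\pi\in S$ such that $v(\pi)=\theta V+O(\theta^2\omega^{O(1)})$, $\|\pi-\id\|_1\le C\theta$, and
\begin{equation}\label{eq:wild}
|\pi|_\sigma\le C\eps^{-O(1)}\omega^{K\sigma}H_\sigma\qquad\text{for all $\sigma\geq1$.}
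\end{equation}
\end{lem}

\begin{proof}
For maps that satisfy~\eqref{eq:wild}, rule~\ref{I} holds with $\omega^{K+1}$ in place of $\omega$. For $t\in I\cap\theta\Z^D$ the numbers $t_l/\delta$ are integers, and we consider the words
\[
\xi_t=\gamma_1^{t_1/\delta}\cdots\gamma_D^{t_D/\delta},\qquad z_{j,t}=\xi_t\,\tilde g_j^k\,y_j\,\tilde g_j^{-k}\,\xi_t^{-1}.
\]
We have $\gamma_l=\Exp(\delta X_l)$, and $X_l$ is bounded in $C^3$. So $|\xi_t|_2\le C$ by~\eqref{eq:long}, and the usual estimate for Euler's method gives $\|\xi_t-T^X_t\|_1\le C\delta$. By~\eqref{eq:conj},
\begin{equation}\label{eq:vz}
v(z_{j,t}^{\pm1})=\pm\,\delta\lambda^{m+1}(T^X_t)_*\widehat\Delta_j+O(\delta^2\omega^{O(1)}).
\end{equation}

In the words $z_{j,t}^{\pm1}$ replace each inverse of a letter by the element of $S$ given by Proposition~\ref{prop:inverses}. Call the results $z_{j,t,\pm}\in S$. The words have length at most $C/\delta$, and their initial segments have Lipschitz constants at most $C\Lambda^{2k}$. So the replacement changes them by at most $C\Lambda^{2k}\eps^B/\delta\le\delta^2$ in $C^0$. Hence~\eqref{eq:vz} also holds for $z_{j,t,\pm}$.

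Each $z_{j,t,\pm}$ is a product of five factors. The two outer ones are products of at most $C/\delta$ tame maps, each $C\delta$-close to the identity in $C^1$ by~\ref{I}. By~\eqref{eq:long} they are tame and bounded in $C^1$, and so is the central factor. The other two are $k$-th powers of tame $\Lambda$-Lipschitz maps. Since $k^C\le C\eps^{-1}$ and $\Lambda^{3k}\le\omega^K$, inequalities \eqref{eq:comp} and~\eqref{eq:power} show that $z_{j,t,\pm}$ satisfies~\eqref{eq:wild}. In particular $\|z_{j,t,\pm}-\id\|_1\le\delta\omega^{O(1)}$.

Let $\rho_j$ be given by Lemma~\ref{lem:represent}. Let $\pi$ be the product, in any order, of
\[
1+\big\lfloor|\rho_j(t)|\,\theta^{-1}\lambda^{-m-1}\big\rfloor
\]
copies of $z_{j,t,\pm}$ for each $j$ and $t$. The sign is that of $\rho_j(t)$, and is arbitrary if $\rho_j(t)=0$. There are at most $\theta^{-D-1}\omega^{O(1)}$ factors, and their $C^1$-distances to the identity add up to at most $\theta\omega^{O(1)}$. Thus $\pi$ satisfies~\eqref{eq:wild} by~\eqref{eq:long}. Since $\delta=\theta^{D+2}$, formulas \eqref{eq:sum} and~\eqref{eq:vz} give
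\[
v(\pi)=\theta\sum_{j,t}\theta^D\rho_j(t)\,(T_t^X)_*\widehat\Delta_j+O(\theta^2\omega^{O(1)}).
\]
The sum is a Riemann sum of mesh $\theta$ for $\sum_j\mathcal A^X_{\rho_j}\widehat\Delta_j$, and the integrand is $\omega^{O(1)}$-Lipschitz in $t$. Hence $v(\pi)=\theta V+O(\theta^2\omega^{O(1)})$. Finally, let $V_0$ be as in~\eqref{eq:mollify}. By interpolation $\|v(\pi)-\theta V_0\|_1\le\theta^2\omega^{O(1)}$, and so $\|\pi-\id\|_1\le C\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:refine}}\label{sec:proof-refine}
Let $f\in G$ satisfy $\|f-\id\|_s\le\varrho$. Put $f_\tau=\Exp(\tau v(f))$ and $V_\tau=(\partial_\tau f_\tau)\circ f_\tau^{-1}$. Then $\|V_\tau\|_s\le C$ and $v(f_{\tau+\theta}f_\tau^{-1})=\theta V_\tau+O(\theta^2)$. For $\tau=0,\theta,\dots,1-\theta$ let $\pi_\tau\in S$ be given by Lemma~\ref{lem:realize} for $V_\tau$, and set $g=\pi_{1-\theta}\cdots\pi_\theta\pi_0$. The maps $f_1f_\tau^{-1}$ are uniformly Lipschitz, and so
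\[
\|g-f\|_0\le\theta\omega^{O(1)}\le\tfrac12\eps^\kappa .
\]
By~\eqref{eq:long}, $g$ satisfies~\eqref{eq:wild}. By Ascoli's theorem, finitely many of these maps $g$ form a set $\mathcal N'\subset S$ that satisfies~\ref{N1} with $\eps^\kappa$ in place of $\eps$. Since $L$ is large, \eqref{eq:wild} implies~\eqref{eq:growth}. In particular $H_R(\mathcal N')\le C\omega^{(K+3/2)R}\le\omega^{\kappa R/2}$, which is~\ref{N2}. \qed

\subsection{Proof of Theorem~\ref{thmA}}
Take $\nu=\nu_0$, and fix $\omega$ large. If $\|f-\id\|_s\le\varrho$, mollifying $v(f)$ at scale $\omega^{-1/2}$ gives $f'\in G$ with
\[
\|f-f'\|_0\le C\omega^{-s/2}<\eps/3,\qquad|f'|_R\le C\omega^{(R-s)/2}<\omega^{R/2}.
\]
By Ascoli's theorem we can select finitely many of these maps, $f_1,\dots,f_n$, so that every such $f$ is within $2\eps/3$ of one of them. Define
\[
\mathscr U_i=\big\{g\in G:\ \|g-f_i\|_0<\eps/3,\ \ |g|_R<\omega^{R/2}\big\}.
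\]
These sets are non-empty and $C^R$-open. A semigroup $S$ that meets all of them contains a $(\nu_0,\omega)$-net.

Suppose now that $S$ contains a $(\nu,\omega)$-net to which Theorem~\ref{thm:refine} applies. Then it contains $(\nu,\omega_p)$-nets $\mathcal N_p$ with $\omega_p=\omega^{\kappa^p}$ for all $p$. Fix $\sigma\geq R$ and let $x_p=\log H_\sigma(\mathcal N_p)/\log\omega_p$. By~\eqref{eq:growth} we have $\kappa x_{p+1}\le x_p+(K+1)\sigma+o(1)$. Hence
\[
\limsup_{p\to\infty}x_p\le\frac{(K+1)\sigma}{\kappa-1}<\frac\sigma4 .
\]
For $\sigma=2R$ this says that $\mathcal N_p$ is a $(2\nu,\omega_p^{1/2})$-net for all large $p$. By induction, for every $\nu=2^i\nu_0$ the semigroup $S$ contains $(\nu,\omega)$-nets with $\omega$ arbitrarily large.

Fix such a $\nu$, and let $f\in G$ satisfy $\|f-\id\|_s\le\varrho$. By \eqref{eq:interp}, and since $L\geq4$, the element $g$ given by~\ref{N1} satisfies
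\[
\|f-g\|_\nu\le C_f\,\eps^{3/4}\omega^{\nu/2}=C_f\,\omega^{-\nu/4}.
\]
So the $C^\nu$-closure of $S$ in $G$ is a semigroup containing a neighborhood of the identity. As $G$ is connected, this closure is $G$. Since $\nu$ is arbitrarily large, $S$ is dense in the $C^\infty$-topology. \qed

\section{Prescribed countable sets}\label{sec:countable}

We first show that three more generators suffice to pass from approximation to equality. We use the following results. Every countable subset of $G$ lies in a finitely generated subgroup~\cite[Theorem~1.2]{LRM18}. For any open cover of $M$, the group $G$ is generated by diffeomorphisms that are isotopic to the identity with compact support in an element of the cover (the fragmentation lemma). The identity component of the group of compactly supported $C^\infty$-diffeomorphisms of a ball is perfect~\cite{Thu74}.

\begin{prop}\label{prop:countable}
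Let $S$ be a dense semigroup generated by $f_1,\dots,f_n\in G$, and let $\mathcal C\subset G$ be countable. For a dense set of triples $(a,b,b')\in G^3$, the semigroup generated by $f_1,\dots,f_n,a,b,b'$ contains $\mathcal C$.
\end{prop}

\begin{proof}
The inverses of the elements $w\in f_1\cdots f_nS$ are dense. Take $a=w^{-1}$ for such a $w$. Writing $w=w'f_iw''$ we get $f_i^{-1}=w''aw'$. So $f_1,\dots,f_n,a$ generate a semigroup $\Gamma$ which is a dense subgroup. It suffices to find $g\in G$ such that $\mathcal C$ lies in the group generated by $\Gamma$ and $g$. Indeed, we can then choose $b$ and $b'$ freely in the dense sets $g\Gamma$ and $g^{-1}\Gamma$.

Take an open ball $U$ whose closure has pairwise disjoint iterates under some $f_0\in G$. The translates of $U$ by $\Gamma$ cover $M$. By the three results above, there are $\phi_1,\dots,\phi_{2q}\in G$ supported in $U$ such that $\mathcal C$ lies in the group generated by $\Gamma$ and the commutators $[\phi_{2i-1},\phi_{2i}]$. Choose $f\in\Gamma$ so close to $f_0$ that the sets $f^p(U)$, $|p|\le4^q$, are pairwise disjoint. Put
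\[
g=\prod_{l=1}^{2q}f^{2^l}\phi_l\,f^{-2^l},\qquad g_i=f^{-2^i}g\,f^{2^i}.
\]
The map $g_i$ equals $\phi_i$ on $U$, and the rest of its support lies in the sets $f^{2^l-2^i}(U)$ with $l\neq i$. A non-zero difference $2^l-2^i$ determines $l$ and $i$. So, for $i\neq j$, the supports of $g_i$ and $g_j$ meet only inside $U$, and $[g_i,g_j]=[\phi_i,\phi_j]$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
By Theorem~\ref{thmA}, the first $n$ maps of any family in $\mathscr U$ generate a dense semigroup. We keep them fixed and perturb the last three according to Proposition~\ref{prop:countable}. \qed

\subsection{Proof of Theorem~\ref{thmC}}
Here $G$ is the group of orientation-preserving diffeomorphisms of $\R/\Z$, and $R_\theta$ is the rotation by $\theta$. We use the theorem of Herman and Yoccoz~\cite{Her79,Yoc84}: an element of $G$ with Diophantine rotation number is conjugate in $G$ to a rotation.

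The open set is given by a covering condition for the dynamics induced on pairs of points. Let $A_1^0,\dots,A_4^0$ be the maps $x\pm\frac1{10}\cos2\pi x$ and $x\pm\frac1{10}\sin2\pi x$ of $\R$. For all $x,y\in\R$,
\[
\max_i\big(A_i^0(y)-A_i^0(x)\big)-(y-x)\geq\frac{|e^{2\pi\mathrm iy}-e^{2\pi\mathrm ix}|}{10\sqrt2}\geq\frac14\operatorname{dist}(y-x,\Z).
\]
Let $\mathscr O$ be the set of families $(a_1,\dots,a_9)$ in which $a_6$ reverses orientation, the other maps preserve it, and the lifts $A_i$ of $a_1,\dots,a_4$ satisfy $\|(A_i-A_i^0)'\|_0<1/4$. This set is $C^1$-open, and its elements satisfy
\begin{equation}\label{eq:pairs}
\max_{i\le4}\big(A_i(y)-A_i(x)\big)\geq y-x\qquad\text{for all $x,y\in\R$.}
\end{equation}
We make three arbitrarily small perturbations of a given family in $\mathscr O$.

Let $t>0$ be small and $x_0=y_0=0$. Given $x_p$ and $y_p$, choose $i$ realizing the maximum in~\eqref{eq:pairs} for this pair. Put $x_{p+1}=A_i(x_p)$ and $y_{p+1}=A_i(y_p)+t$. Then $y_p-x_p\geq pt$, which exceeds $2$ for some $p$. Let $W_\tau$ be the corresponding composition of $p$ of the maps $A_i+\tau$. The translation number of $W_\tau$ is continuous in $\tau$ and differs from $W_\tau(0)$ by at most $1$. It is therefore not constant on $[0,t]$, and it is Diophantine for some $\tau$ in this interval. Replace $a_i$ by $R_\tau a_i$ for $i\le4$. After a smooth change of coordinates, $a_1,\dots,a_4$ generate a semigroup containing an irrational rotation.

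Let $H$ be the closure of the semigroup generated by $a_1,\dots,a_5$. It contains all the rotations, whatever $a_5$ is. For $f\in H$ there is $\theta$ such that $R_\theta f$ has Diophantine rotation number. Then $(R_\theta f)^{-1}$ is a limit of positive powers of $R_\theta f$, and so $f^{-1}\in H$. Thus $H$ is a closed subgroup. By Trotter's formula, which converges in $C^\infty$ by~\eqref{eq:long}, the vector fields whose flows lie in $H$ form a closed vector space $\mathfrak h$. It is invariant under $H$, and hence it is a Lie algebra.

The algebra $\mathfrak h$ contains $\partial_x$ and $(a_5)_*\partial_x=Y\partial_x$, where $Y=a_5'\circ a_5^{-1}$. Every positive function close to $Y$ is, up to a constant factor, of this form for some map close to $a_5$. So we can perturb $a_5$ to make the Fourier coefficients of $Y$ of orders $1$ and $2$ non-zero. The complexification of $\mathfrak h$ is closed and invariant under rotations, so it then contains the fields $\mathsf e_k=e^{2\pi\mathrm ikx}\partial_x$ for $|k|\le2$. Since $[\mathsf e_k,\mathsf e_l]=2\pi\mathrm i(l-k)\mathsf e_{k+l}$, it contains all of them. Therefore $H$ contains every flow, and $H=G$.

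Finally, apply Proposition~\ref{prop:countable} to $a_1,\dots,a_5$ and to the countable set $(\mathcal C\cup\mathcal Ca_6^{-1})\cap G$, and perturb $(a_7,a_8,a_9)$ accordingly. The resulting semigroup contains that set and $a_6$, and hence it contains $\mathcal C$. \qed

\end{document}
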